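\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem*{teo*}{Theorem}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{teoC}{Theorem C}
\newtheorem{defin}[teo]{Definition}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[teo]{Remark}
\newtheorem{say}[teo]{}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\spl}{\mathfrak{sp}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Mon}{\operatorname{Mon}}
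\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hf}{H_{\mathrm{fix}}}
\newcommand{\Hv}{H_{\mathrm{var}}}

\begin{document}

\title[Severi varieties with maximal monodromy]{Maximal monodromy for Severi varieties of K3, abelian and toric surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{\textit{2020 Mathematics Subject Classification}. 14D05, 14D07, 14H10, 14H40, 14J28.}

\begin{abstract}
We determine the algebraic monodromy group of every irreducible component of the space of curves of geometric genus $g\geq 9$ on a projective K3, abelian or toric surface. Nothing is assumed on the class or on the singularities of the curves, and the surface need not be general. The group is $\Sp_{2g}$, unless the curves come from an abelian surface, in which case it is $\Sp_{2g-4}$. This follows from a criterion for families of curves carrying a logarithmic two-form. Its proof rests on a bound for the number of moduli of a family whose Hodge bundle has a large flat subbundle.
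\end{abstract}

\maketitle

\section{Introduction}

\begin{say}
This paper computes the monodromy of complete families of singular curves on certain complex surfaces. Let $S$ be a smooth projective surface. By a \emph{Severi variety of genus $g$} on $S$ we mean an irreducible component of the locus, in the Hilbert scheme of $S$, of integral curves of geometric genus $g$. Over a dense open subset $V$ of a Severi variety, the normalizations of the curves form a smooth family $\pi:\CC\to V$.

For any smooth family of curves over a variety, with fibre $C$, let $\Mon^0$ be the identity component of the Zariski closure of the monodromy group on $H^1(C,\Q)$. Let $\Hf$ be the space of its invariants and $\Hv$ the orthogonal complement. Then
\[
\Mon^0\subseteq \Sp(\Hv),
\]
and the monodromy is called \emph{maximal} if equality holds. For the smooth hyperplane sections of $S$, Lefschetz theory shows that the monodromy is maximal and that $\Hf=H^1(S,\Q)$, see \cite[\S5]{weil1}. The description of the correspondences on such a curve goes back to Severi and Zariski \cite{zariski}, see also \cite{cvdg}.

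The same question for singular curves is harder, since one has no substitute for a Lefschetz pencil. Severi varieties are known to be irreducible for the plane \cite{harris} and, in genus at least $4$, for the primitive class of a general K3 surface \cite{bl}. But there can be several components on abelian and toric surfaces \cite{zahariuc,lt}, and on an arbitrary K3 surface neither the components nor their boundaries are understood. We bypass these problems with a criterion that involves only the general member of the family.

We call a family \emph{Lagrangian} if $\CC$ carries a logarithmic two-form whose contraction with tangent vectors gives an isomorphism $T_V\cong\pi_*\omega_{\CC/V}$. Our results hold under the following condition on the genus:
\begin{equation}\label{star}\tag{$\star$}
g\geq 9,\quad\text{or}\quad 5\leq g\leq 8\ \text{ and the general fibre has Clifford index}\neq 1.
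\end{equation}
The curves of Clifford index $1$ are the trigonal curves and the smooth plane quintics. Hyperelliptic curves are allowed.

\begin{teoA}
A Lagrangian family of curves satisfying \eqref{star} has maximal monodromy:
\[
\Mon^0=\Sp(\Hv).
\]
\end{teoA}

(See Theorem \ref{main}.) The proof starts from the cubic form of Donagi and Markman \cite{dm}, which forces $\Mon^0_\C$ to be a product of symplectic groups. If there were two factors, we would obtain a subfamily with $g-k$ moduli along which $k\geq g/2$ independent holomorphic forms have constant periods. The main step is to rule this out.

\begin{teo*}
Consider a family of curves of genus $g\geq 9$ over a complex manifold $B$, with injective Kodaira--Spencer map. If its Hodge bundle has a flat subbundle of rank $k$ with $g/2\leq k\leq g-1$, then $\dim B\leq g-k-1$.
\end{teo*}

(See Theorem \ref{bound}.) For one-parameter families, bounds on $k$ have been studied in connection with Xiao's conjecture, e.g.\ in \cite{xiao,bgn,gst,bpz}. Here we need a bound that involves the dimension of the base, and we need the exact constant: $\dim B\leq g-k$ would give no information.
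\end{say}

\begin{say}
Severi varieties on K3 and abelian surfaces give Lagrangian families. After identifying $\Hf$, we get our main application.

\begin{teoB}
Let $S$ be a projective K3 surface or an abelian surface, and let $V$ be any Severi variety of genus $g$ on $S$ satisfying \eqref{star}.
\begin{enumerate}
\item If $S$ is abelian, then $\Hf=H^1(S,\Q)$ and $\Mon^0=\Sp_{2g-4}$.
\item If $S$ is a K3 surface, then $\Mon^0=\Sp_{2g}$, unless there is a dominant rational map $A\dashrightarrow S$ from an abelian surface such that the general curve of $V$ is the birational image of a curve on $A$. In that case $\Mon^0=\Sp_{2g-4}$.
\end{enumerate}
\end{teoB}

(See Theorem \ref{K3}.) The exception occurs on every Kummer surface, and never when the Picard number is at most $16$. Apart from it, the Jacobian of the normalization of a very general curve in (2) has endomorphism ring $\Z$. Earlier work on these families has concentrated on their variation in moduli, see \cite{dh,bakker} for smooth curves and \cite{cg} for the existence of families with maximal variation. To our knowledge, even the simplicity of the very general Jacobian was not known for an arbitrary component.
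\end{say}

\begin{say}
Since the two-form in Theorem A may have logarithmic poles, the criterion also applies to rational surfaces with an \emph{anticanonical cycle}, that is, a reduced, nodal and singular anticanonical curve. Smooth projective toric surfaces and del Pezzo surfaces of degree at least $2$ are of this kind.

\begin{teoC}
On a smooth projective rational surface with an anticanonical cycle, every Severi variety of genus $g$ satisfying \eqref{star} has $\Mon^0=\Sp_{2g}$.
\end{teoC}

(See Theorem \ref{toric}.) For linear systems of smooth curves on toric surfaces much finer results are available \cite{salter}. Theorem C concerns only the Zariski closure, but it allows any number of singular points and any component.

Section \ref{sec:prelim} collects the facts we need on monodromy and Lagrangian families. Section \ref{sec:flat} contains the bound on families with a flat subbundle, and Theorem A is deduced in Section \ref{sec:max}. Sections \ref{sec:K3} and \ref{sec:toric} are devoted to Theorems B and C.
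\end{say}

\section{Preliminaries on Lagrangian families of curves}\label{sec:prelim}

\begin{say}\label{mon}
Let $\pi:\CC\to V$ be a smooth projective family of curves of genus $g\geq2$ over a smooth connected quasi-projective variety. The group $\Mon^0$ does not change if we replace $V$ by a dense open subset or by a connected finite \'etale cover. We do so freely, and we always assume that the monodromy group is contained in $\Mon^0$.

Let $C$ be a fibre and let $Q$ be the intersection form on $H^1(C,\C)$. A class $\xi\in H^1(T_C)$ gives by cup product a map $H^0(K_C)\to H^1(\OO_C)$. We regard it as an endomorphism of $H^1(C,\C)$ of Hodge type $(-1,1)$. The differential of the period map sends a tangent vector to the endomorphism attached to its Kodaira--Spencer class.

The complexified Lie algebra $\g$ of $\Mon^0$ is semisimple \cite[4.2.9]{hodge2}, hence it is the annihilator of the invariant tensors. By the theorem of the fixed part \cite[4.1]{hodge2}, the invariant tensors form constant Hodge structures. Therefore $\g$ has a Hodge decomposition
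\[
\g=\p\oplus\kk\oplus\bar\p,\qquad \p=\g^{-1,1},\quad \kk=\g^{0,0},
\]
and the differential of the period map takes values in $\p$.
\end{say}

\begin{say}
A regular differential form on a smooth variety is \emph{logarithmic} if it has logarithmic poles along the boundary of a normal crossing compactification. This does not depend on the compactification and is preserved by pullback. Logarithmic forms are closed, and they inject into cohomology \cite[3.2.13--14]{hodge2}.

Since the fibres of $\pi$ are curves, there is a natural map $\Omega^2_\CC\to\pi^*\Omega^1_V\otimes\omega_{\CC/V}$. So a two-form $\sigma$ on $\CC$ defines a \emph{contraction map} $c:T_V\to\pi_*\omega_{\CC/V}$.
\end{say}

\begin{defin}
The family is \textbf{Lagrangian} if there is a logarithmic two-form $\sigma$ on $\CC$ whose contraction map $c$ is an isomorphism.
\end{defin}

For such a family and $\alpha\in H^0(K_C)$, we write $\xi_\alpha\in H^1(T_C)$ for the Kodaira--Spencer class of $c^{-1}(\alpha)$. The next lemma is the cubic condition of \cite{dm}.

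\begin{lemma}\label{cubic}
Let $\pi$ be a Lagrangian family.
\begin{enumerate}
\item Locally on $V$, in a flat trivialization, $c=d\lambda$ for a holomorphic map $\lambda$ with values in $H^1(C,\C)$.
\item We have $\xi_\alpha\beta=\xi_\beta\alpha$ for all $\alpha,\beta\in H^0(K_C)$. Thus $Q(\xi_\alpha\beta,\gamma)$ is a symmetric trilinear form.
\item Suppose that $H^1(C,\C)=U\oplus U'$, where both summands are compatible with the Hodge decomposition and stable under $\p$. Then $\xi_\alpha\beta=0$ for $\alpha\in U^{1,0}$ and $\beta\in U'^{\,1,0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The period of $c$ along a flat family of cycles is the one-form obtained by integrating $\sigma$ along these cycles. It is closed because $\sigma$ is, and this gives (1). The second derivatives of $\lambda$ are symmetric, and reducing them modulo $H^{1,0}$ gives (2). In (3), the vector $\xi_\alpha\beta=\xi_\beta\alpha$ lies in $U'\cap U=0$.
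\end{proof}

\section{Families of curves with a large flat subbundle}\label{sec:flat}

This section is independent of the previous one. Its goal is the following bound.

\begin{teo}\label{bound}
Let $\pi:\CC\to B$ be a holomorphic family of curves of genus $g\geq5$ over a connected complex manifold, with everywhere injective Kodaira--Spencer map. If $g\leq 8$, assume that no fibre has Clifford index $1$. Let $\mathcal W\subset\pi_*\omega_{\CC/B}$ be a subbundle of rank $k$ preserved by the Gauss--Manin connection, with $g/2\leq k\leq g-1$. Then
\[
\dim B\leq g-k-1.
\]
\end{teo}

\begin{say}\label{setup}
Let $C$ be a curve of genus $g\geq 5$, write $K=K_C$, and let $W\subset H^0(K)$ be a subspace of dimension $k$, with $3\leq k\leq g-1$. Let $D$ be the base divisor of $W$ and $L=K(-D)$. Define a vector bundle $N$ by
\[
0\to L^{-1}\to W^*\otimes\OO_C\to N\to0 .
\]
For $\xi\in H^1(T_C)$, let $\bar\xi$ be its image in $H^1(T_C(D))=H^1(L^{-1})$. If $\xi W=0$, then $\bar\xi$ belongs to
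\begin{equation}\label{kernel}
\ker\big(H^1(L^{-1})\to W^*\otimes H^1(\OO_C)\big)\cong H^0(N)/W^*.
\end{equation}
We first bound this space for curves of Clifford index at least $2$. The last step of the proof is a variant of Castelnuovo's lemma, close to a result of Mirandola and Z\'emor on products of codes \cite{mz}.
\end{say}

\begin{lemma}\label{cliff}
If $C$ has Clifford index at least $2$, then $h^0(N)\leq g-1$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the normalization of the image of $C\to\PP^{k-1}$, and let $m$ be the degree of $C\to\Gamma$. Let $F_1,\dots,F_{k-2}$ be the fibres over general points of $\Gamma$, and put $F=\sum F_i$. By the general position theorem, the sections in $W$ vanishing on $F$ form a pencil which generates $L(-F)$. Comparing the kernels of the evaluation maps, as in \cite[\S1.4]{laz}, we get an exact sequence
\[
0\to\bigoplus_i\OO_C(F_i)\to N\to L(-F)\to0 .
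\]
Hence
\begin{equation}\label{filtr}
h^0(N)\leq\sum_ih^0(F_i)+h^0(L(-F)).
\end{equation}

\emph{Step 1: $m\geq2$.} By assumption, a line bundle $M$ with $h^0(M)\geq2$ and $h^1(M)\geq2$ satisfies $h^0(M)\leq\frac12\deg M$. As $h^1(F_i)\geq k-1\geq2$, we get $h^0(F_i)\leq m/2$; this is also true when $h^0(F_i)=1$. If $h^1(L(-F))\geq2$, then \eqref{filtr} gives $h^0(N)\leq\frac12\deg L\leq g-1$. Otherwise $h^1(L(-F))=h^0(D+F)=1$, so that $h^0(L(-F))=g-\deg D-\deg F$. Then $h^0(N)\leq g-\frac12\deg F\leq g-1$.

\emph{Step 2: $m=1$.} Now the $F_i$ are general points, and \eqref{filtr} gives $h^0(N)\leq h^0(L)\leq g$. Suppose that $h^0(N)=g$. Then $D=0$, since $K$ has no base points. By \eqref{kernel} and Serre duality, $W\cdot H^0(K)$ has codimension $g-k$ in $H^0(2K)$.

Let $\alpha\in W$ be general, and let $Z$ be its divisor, which consists of $2g-2$ distinct points. Let $\bar W\subset\bar H$ be the images of $W$ and $H^0(K)$ in $H^0(K|_Z)$. They have dimensions $k-1$ and $g-1$. Since $m=1$, the monodromy of $Z$ as $\alpha$ varies is the full symmetric group \cite[III.1]{acgh}. Therefore any $k-1$ points of $Z$ impose independent conditions on $\bar W$, and any $g-1$ points impose independent conditions on $\bar H$.

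The kernel of the restriction of $H^0(2K)$ to $Z$ is $\alpha H^0(K)$, so $\bar W\cdot\bar H$ has dimension $g+k-3$. By the residue theorem, $\bar H$ is its own orthogonal for the nondegenerate pairing $(\beta,\gamma)\mapsto\sum_Z\operatorname{Res}(\beta\gamma/\alpha)$. Hence
\[
\Sigma=\{s\in H^0(\OO_Z):\ s\bar W\subset\bar H\}
\]
is the annihilator of $\bar W\cdot\bar H$, and $\dim\Sigma=g-k+1$.

A nonzero $s\in\Sigma$ vanishes at no more than $g-k$ points. Indeed, suppose that it vanishes at $g-k+1$ points and not at $p$. Choose $w\in\bar W$ vanishing at $k-2$ further points, different from $p$, and not at $p$. Then $sw$ is a nonzero element of $\bar H$ with $g-1$ zeros, which is impossible.

Let $\Lambda\subset Z$ consist of $g-3$ points and let $I\subset\Lambda$ consist of $k-3$ points. There is a nonzero $s\in\Sigma$ vanishing on $\Lambda\smallsetminus I$, and it has no other zeros. So the two pencils $\bar H(-\Lambda)$ and $s\bar W(-I)$ coincide. In other words:
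\begin{equation}\label{pencils}
\text{$\bar H(-\Lambda)$ and $\bar W(-I)$ define the same map $Z\smallsetminus\Lambda\to\PP^1$, up to $\operatorname{PGL}_2$.}
\end{equation}

\emph{Step 3.} In the canonical embedding, $Z$ lies in a hyperplane $\PP^{g-2}$. Choose coordinates $x_1,\dots,x_{g-1}$ on it whose coordinate points $p_1,\dots,p_{g-1}$ belong to $Z$. Let $Z'$ be the set of the remaining $g-1$ points; their coordinates are all nonzero. For $i\geq2$, the function $x_1/x_i$ is the projection from $\Lambda_i=\{p_j:j\neq1,i\}$. The set $\Lambda_i\cap\Lambda_2$ has at least $g-4\geq k-3$ points. By \eqref{pencils}, on $Z'\cup\{p_1\}$ the function $x_1/x_i$ is a M\"obius transform of $t=x_1/x_2$. Both take the value $\infty$ at $p_1$, so
\[
x_1/x_i=a_i(t-b_i)\quad\text{on }Z',\qquad a_i\neq0 .
\]
The $b_i$ are distinct, because $Z'$ is not contained in a hyperplane of $\PP^{g-2}$. Thus
\[
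t\longmapsto\Big(1:\frac1{a_2(t-b_2)}:\dots:\frac1{a_{g-1}(t-b_{g-1})}\Big)
\]
is a rational normal curve of degree $g-2$. It contains $Z'$ and all the $p_i$. As $2g-2>2(g-2)$, it lies on every quadric containing $C$. This contradicts the Enriques--Petri theorem \cite[III.3]{acgh}, by which a canonical curve of Clifford index at least $2$ is an intersection of quadrics.
\end{proof}

For hyperelliptic and trigonal curves we bound only the deformations which preserve the pencil. The hyperelliptic case is an infinitesimal form of Pirola's rigidity theorem \cite{pirola}, and the forms $\mu_\xi$ below are the adjoint forms of \cite{cp}.

\begin{lemma}\label{gonal}
Let $\varphi:C\to\PP^1$ have degree $2$ or $3$; in the second case assume $g\geq9$ and $k\geq5$. Let $T$ be a subspace of $\ker\big(H^1(T_C)\to H^1(\varphi^*T_{\PP^1})\big)$ such that $TW=0$ and $\xi\mapsto\bar\xi$ is injective on $T$. Then $\dim T\leq g-k-1$.
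\end{lemma}

\begin{proof}
Write $\varphi_*\OO_C=\OO\oplus E^*$, so that $\varphi_*K=\OO(-2)\oplus E(-2)$. In degree $2$ we have $E(-2)=\OO(b)$ with $b=g-1$. In degree $3$ we have
\[
E(-2)=\OO(a)\oplus\OO(b),\qquad a\leq b,\quad a+b=g-2 .
\]
Here $3b\leq2g-2$, because $K\otimes\varphi^*\OO(-b)$ has a section. So $a\geq(g-4)/3$, and hence $a\geq2$. Let $t$ be the coordinate on $\PP^1$. The span of $W$ over $\C(t)$ has dimension $1$ or $2$.

\emph{Case 1: the span has dimension $1$.} This always holds in degree $2$. We have $L=\varphi^*\OO(n)$ with $n\leq b$, and $N=\varphi^*N_0$, where $N_0=(W^*\otimes\OO)/\OO(-n)$. Since $H^0(N_0^*)=0$, we can write
\[
N_0=\bigoplus_{i=1}^{k-1}\OO(n_i),\qquad n_i\geq1,\quad\sum n_i=n .
\]
Consider the decomposition $H^1(L^{-1})=H^1(\OO(-n))\oplus H^1(E^*(-n))$. The first component of $\bar\xi$ is the restriction of the functional $\xi\in H^0(2K)^*$ to $\varphi^*H^0(K_{\PP^1}(n))$. This space is contained in $H^0(K\otimes\varphi^*K_{\PP^1})$, which is annihilated by $T$. So the first component vanishes, and by \eqref{kernel} the space $T$ injects into $H^0(N_0\otimes E^*)$. The summand $\OO(-b-2)$ of $E^*$ does not contribute. Thus $T=0$ in degree $2$, while in degree $3$
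\[
\dim T\leq\sum_ih^0(\OO(n_i-a-2))\leq\sum_i(n_i-1)\leq b-k+1\leq g-k-1 .
\]

\emph{Case 2: the span has dimension $2$.} Let $R$ be the ramification divisor, so that $\varphi^*T_{\PP^1}=T_C(R)$. On an affine cover, represent $\xi\in T$ by a cocycle $\theta_i-\theta_j$, where the $\theta_i$ are sections of $T_C(R)$ depending linearly on $\xi$. For $\alpha\in W$ we have $\xi\alpha=0$. So there are regular functions $f_{i,\alpha}$ such that
\[
\eta_\alpha=\alpha(\theta_i)-f_{i,\alpha}
\]
is a global section of $\OO_C(R)$. Its trace is a regular function on $\PP^1$, and we normalize $\eta_\alpha$ by requiring $\Tr\eta_\alpha=0$. The form
\[
\mu_\xi(\alpha,\beta)=\alpha\eta_\beta-\beta\eta_\alpha=\beta f_{i,\alpha}-\alpha f_{i,\beta}
\]
is holomorphic, so its trace vanishes.

Let $P\subset\C(C)$ be the space of functions of trace zero. It has dimension $2$ over $\C(t)$, and the trace form is nondegenerate on it. We view $W$ inside $P$ by dividing by $dt$. We have just shown that $\Tr(\alpha\eta_\beta)=\Tr(\beta\eta_\alpha)$. Take a basis $\alpha_1,\alpha_2\in W$ of $P$, and define a $\C(t)$-linear endomorphism of $P$ by $M\alpha_i=\eta_{\alpha_i}$. It is self-adjoint. For any $\alpha\in W$,
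\[
\Tr(\alpha_i\eta_\alpha)=\Tr(\alpha\, M\alpha_i)=\Tr(\alpha_i\,M\alpha),
\]
so $\eta_\alpha=M\alpha$. Therefore $\mu_\xi$ extends to an alternating $\C(t)$-bilinear map.

Let $E'\subset\varphi_*K$ be the subsheaf generated by $W$. It is globally generated of rank $2$, so $\deg E'=h^0(E')-2\geq k-2$. The sections $\alpha\wedge\beta$ generate $\det E'$, hence $\mu_\xi$ is a morphism $\det E'\to\varphi_*K$.

Suppose that $\mu_\xi=0$. Then there is a rational vector field $\theta$ with $\eta_\alpha=\alpha(\theta)$ for all $\alpha\in W$. The functions $\alpha(\theta_i-\theta)=f_{i,\alpha}$ are regular, so $\theta_i-\theta$ is a section of $T_C(D)$. Thus $\bar\xi=0$ and $\xi=0$. We conclude that
\[
\dim T\leq h^0\big((\varphi_*K)(2-k)\big)=\max(a-k+3,0)+\max(b-k+3,0).
\]
If $a\geq k-3$, the right hand side equals $g-2k+4$, which is at most $g-k-1$ since $k\geq5$. Otherwise it equals $\max(g+1-a-k,0)$, which is at most $g-k-1$ since $a\geq2$.
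\end{proof}

It remains to deal with the classes $\xi$ such that $\bar\xi=0$. For this we use the actual family, following an argument of Arbarello and Cornalba \cite{ac}.

\begin{lemma}\label{torsion}
In the situation of Theorem \ref{bound}, either $\dim B\leq g-k-1$, or there is a point $b\in B$ such that $\xi\mapsto\bar\xi$ is injective on $T_bB\subset H^1(T_{C_b})$.
\end{lemma}

\begin{proof}
Note that $k\geq3$. Shrinking $B$, choose a flat basis $\alpha_1,\dots,\alpha_k$ of $\mathcal W$. Let $\mathbb F_b\subset\C(C_b)$ be the smallest subfield containing $\C$ and the ratios $\alpha_i/\alpha_1$ and stable under $u\mapsto du/\alpha_1$. It is the function field of a curve $C'_b$, and all the $\alpha_i$ are pulled back from holomorphic forms on $C'_b$.

Suppose that $C_b\to C'_b$ has degree $n\geq2$. Then
\[
2k-1\geq g-1\geq n(g(C'_b)-1)\geq n(k-1).
\]
So $n=2$ and $g(C'_b)=k$, and $\mathcal W_b$ is the space of invariant forms of an involution. The points $b$ at which such an involution exists form a closed analytic subset of $B$. If it is all of $B$, the periods of $C'_b$ are constant, so $C'_b$ is constant by Torelli's theorem. Then $\dim B$ is at most the number $2g-4k+2$ of branch points. This is at most $g-k-1$, because $g\leq2k\leq3k-3$. So we may assume, after shrinking, that $\mathbb F_b=\C(C_b)$ for all $b$.

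We may also assume that the base divisors form a relative divisor $\mathcal D$. If the map $T_B\to R^1\pi_*T_{\CC/B}(\mathcal D)$ is nowhere injective, its kernel contains a nowhere vanishing vector field on some open set. Let $X\to\Delta$ be the restriction of the family to a small integral curve, with coordinate $s$. Then $\partial/\partial s$ lifts to a meromorphic vector field $\theta$ on $X$, with poles in the vertical direction bounded by $\mathcal D$.

Integrating $\alpha_i$ along the fibres, starting from a section, gives a multivalued holomorphic function on $X$ with constant periods. Its differential $\Omega_i$ is a closed holomorphic one-form extending $\alpha_i$. The function $\Omega_i(\theta)$ is holomorphic, so it depends only on $s$. Subtracting $\Omega_i(\theta)\,ds$, we may assume that it is zero. Then the local flow of $\theta$ preserves every $\Omega_i$. It therefore identifies a small open set of $C_0$ with one of $C_s$, respecting all the $\alpha_i$. This gives $\mathbb F_0\cong\mathbb F_s$, that is $C_0\cong C_s$, for all small $s$. This contradicts the injectivity of the Kodaira--Spencer map.
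\end{proof}

\begin{proof}[Proof of Theorem \ref{bound}]
After shrinking $B$, either all fibres have Clifford index at least $2$, or there is a holomorphic family of maps $C_b\to\PP^1$ of degree $2$ or $3$. Degree $3$ is needed only if $g\geq9$, and then $k\geq5$. By Lemma \ref{torsion} we may assume that $\xi\mapsto\bar\xi$ is injective on $T=T_bB$ for some $b$. As $\mathcal W$ is flat, $T$ annihilates $W=\mathcal W_b$. In the first case, \eqref{kernel} and Lemma \ref{cliff} give $\dim T\leq h^0(N)-k\leq g-k-1$. In the second case, $T$ maps to zero in $H^1(\varphi^*T_{\PP^1})$ because $\varphi$ deforms with the curve, and Lemma \ref{gonal} applies.
\end{proof}

\section{Maximal monodromy}\label{sec:max}

We return to a Lagrangian family $\pi:\CC\to V$, with the notation of Section \ref{sec:prelim}. The first two results hold for every $g\geq2$. The restrictions that a cubic form imposes on monodromy are familiar in special K\"ahler geometry, see e.g.\ \cite{cecotti}; we give a full proof of what we need.

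\begin{prop}\label{product}
There is an orthogonal decomposition into complex subvariations
\[
H^1(C,\C)=U_0\oplus U_1\oplus\dots\oplus U_m
\]
such that $U_0=\Hf\otimes\C$ and $\g=\spl(U_1)\oplus\dots\oplus\spl(U_m)$.
\end{prop}

\begin{proof}
The Hodge grading of $\g$ is given by an inner derivation, so every simple ideal is graded. Let $\g_1,\dots,\g_m$ be the simple ideals for which $\p_j=\g_j\cap\p$ is nonzero. The product of two elements of $\p$ is zero as an endomorphism of $H^1(C,\C)$. An irreducible $\g$-module is a tensor product of modules over the simple ideals. So at most one $\g_j$ acts nontrivially on each irreducible summand of $H^1(C,\C)$. Setting $U_j=\g_jH^1(C,\C)$ for $j\geq1$, and letting $U_0$ be the space killed by all the $\g_j$, we obtain an orthogonal decomposition into subvariations. Put $W_j=U_j^{1,0}$.

Fix $j\geq1$. The bundle $W_j$ is not flat, since it is not stable under $\p_j$. So at a general point some $\xi_\alpha$ acts nontrivially on $U_j$. By Lemma \ref{cubic}(3) we can take $\alpha\in W_j$.

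\emph{Step 1: $U_j$ is an irreducible $\g_j$-module.} The Hodge grading operator on $U_j$ differs from an element of $\g_j$ by a semisimple operator commuting with $\g_j$. So if $U_j$ is reducible, it is a direct sum $U'\oplus U''$ of nonzero graded submodules. Both are faithful. For $\alpha\in U'^{\,1,0}$, Lemma \ref{cubic}(3) shows that $\xi_\alpha$ kills $U''$, and hence all of $U_j$. The same holds for $\alpha\in U''^{\,1,0}$, a contradiction.

\emph{Step 2: $\g_j$ contains an element of rank one.} Using $Q$, we identify $\spl(U_j)$ with $\Sym^2U_j$, and $\p_j$ with a subspace of $\Sym^2U_j^{0,1}=\Sym^2W_j^*$. Let $\p_j^{(1)}$ be the space of cubic forms on $W_j$ whose partial derivatives all lie in $\p_j$. It is nonzero by Lemma \ref{cubic}(2), and it is stable under $\kk_j=\kk\cap\g_j$. As $\g_j$ is simple, $\p_j$ is an irreducible $\kk_j$-module. So it is spanned by the partial derivatives of the elements of $\p_j^{(1)}$.

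Choose a Cartan subalgebra in $\kk_j$ and a system of positive roots containing the roots of $\p_j$. Let $(x,h,y)$ be the $\mathfrak{sl}_2$-triple of the highest root, with $x\in\p_j$. The eigenvalues of $\operatorname{ad}h$ lie between $-2$ and $2$. The eigenspace of weight $2$ is $\C x$, and the bracket is a nondegenerate $\C x$-valued pairing on the eigenspace of weight $1$.

Since $x^2=0$ on $U_j$, the weights of $h$ on $U_j$ belong to $\{-1,0,1\}$. The space $X=xU_j$ of weight $1$ lies in $U_j^{0,1}$, and the space $yU_j$ of weight $-1$ lies in $W_j$. So $W_j^*=X\oplus Y$ with $Y$ of weight $0$, and $x$ is a nondegenerate element of $\Sym^2X$. We claim that $\dim X=1$.

As $x$ is a sum of partial derivatives, $\p_j^{(1)}$ contains a nonzero cubic $e$ of weight $3$ or $2$. In the first case $e\in\Sym^3X$, and all its partial derivatives are multiples of $x$. Then $e$ is a cube, $x$ is a square, and $\dim X=1$. In the second case $e\in\Sym^2X\otimes Y$. Its partial derivatives of weight $2$ are multiples of $x$, so $e=x\ell$ with $0\neq\ell\in Y$. The remaining partial derivatives show that $u\ell\in\p_j$ for every $u\in X$. For $u\neq0$ there is $z\in\g_j$ of weight $1$ with $[z,u\ell]=x$. Since $zu=0$, this reads $x=u\cdot z(\ell)$. So $x$ is divisible by every nonzero $u\in X$, and again $\dim X=1$.

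\emph{Step 3.} The simple algebra $\g_j$ is spanned by conjugates of the rank one element $x$. An irreducible subalgebra of a symplectic Lie algebra which is generated by elements of rank one is the whole algebra \cite[Lemme 5.11]{weil1}. Thus $\g_j=\spl(U_j)$.

Finally, let $\g'$ be any simple ideal of $\g$. Suppose that all its Galois conjugates have type $(0,0)$. Their sum then underlies a polarized integral variation of type $(0,0)$, which has finite monodromy. This is impossible, as the monodromy is Zariski dense in $\Mon^0$. So $\g'$ is conjugate to some $\g_j$, and $\g'=\spl(U')$ with $U'=\g'H^1(C,\C)$. The space $U'$ is graded and symplectic, so $\g'\cap\p\neq0$. Hence $\g=\bigoplus\g_j$ and $U_0=\Hf\otimes\C$.
\end{proof}

We keep the notation $W_j=U_j^{1,0}$. The next statement is where we use that $\sigma$ is logarithmic, and not only closed. It is in the spirit of the results of \cite{vgv,bakker} on compact Lagrangian fibrations.

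\begin{prop}\label{KS}
At a general point of $V$, we have $\xi_\alpha=0$ in $H^1(T_C)$ if and only if $\alpha\in W_0$.
\end{prop}

\begin{proof}
If $\alpha\in W_0$, then $\xi_\alpha\beta=\xi_\beta\alpha=0$ for all $\beta$. So the period map is constant along the integral curves of the vector field $c^{-1}(\alpha)$. By Torelli's theorem the fibres are constant along them, and $\xi_\alpha=0$.

For the converse, add a level structure and shrink $V$. We may then assume that the family is pulled back from a family with injective Kodaira--Spencer map over a variety $Z$. We may also assume that $V\to Z$ is smooth and topologically locally trivial, with connected fibres $V_z$. The fibres of $\CC\to Z$ are the products $C_z\times V_z$. On such a fibre, $\sigma$ is the sum of a form pulled back from $V_z$ and of an element
\[
\sigma_z\in H^0(K_{C_z})\otimes\{\text{logarithmic one-forms on }V_z\}\subset H^1(C_z,\C)\otimes H^1(V_z,\C).
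\]
The class $\sigma_z$ is flat over $Z$, being a K\"unneth component of the restriction of $[\sigma]$. Let $A_z\subset H^1(C_z,\C)$ be the smallest subspace such that $\sigma_z\in A_z\otimes H^1(V_z,\C)$. It is monodromy invariant and contained in $H^{1,0}$, so $A_z\subset W_0$ by Proposition \ref{product}. If $\xi_\alpha=0$, then $c^{-1}(\alpha)$ is tangent to $V_z$, and therefore $\alpha\in A_z$.
\end{proof}

We can now prove the criterion.

\begin{teo}\label{main}
Let $\pi:\CC\to V$ be a Lagrangian family satisfying \eqref{star}. Then $\Mon^0=\Sp(\Hv)$.
\end{teo}

\begin{proof}
By Proposition \ref{product}, we have to show that $m\leq1$. Suppose that $m\geq2$, and let $U_1$ have the smallest dimension among $U_1,\dots,U_m$. Put
\[
U=U_0\oplus U_2\oplus\dots\oplus U_m,\qquad W=U^{1,0},\qquad k=\dim W .
\]
Then $g/2\leq k\leq g-1$. Near a general point write $c=d\lambda$ as in Lemma \ref{cubic}(1), and let $\lambda_U$ be the component of $\lambda$ in $U$. The kernel of $d\lambda_U$ is $c^{-1}(W_1)$ at each point. So a fibre $B$ of $\lambda_U$ is a manifold of dimension $g-k$, with tangent spaces $c^{-1}(W_1)$.

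By Proposition \ref{KS}, the family over $B$ has injective Kodaira--Spencer map. By Lemma \ref{cubic}(3), its Kodaira--Spencer classes annihilate $W$. Hence the Gauss--Manin connection along $B$ sends $W$ into $H^{1,0}\cap U=W$. Theorem \ref{bound} now gives $g-k=\dim B\leq g-k-1$, which is absurd.
\end{proof}

\begin{remark}
We do not settle the cases excluded by \eqref{star}, namely $2\leq g\leq4$, and $5\leq g\leq8$ with Clifford index $1$. In those cases we obtain only Proposition \ref{product}.
\end{remark}

\section{Severi varieties of K3 and abelian surfaces}\label{sec:K3}

We first check that Severi varieties give Lagrangian families. For K3 and abelian surfaces the dimension count is well known, see \cite[\S4]{ds}.

\begin{lemma}\label{severi}
Let $V$ be a Severi variety of genus $g\geq2$ on $S$. Assume that $S$ is a K3 surface, an abelian surface, or a rational surface with an anticanonical cycle disjoint from the general curve of $V$. Then $\dim V=g$, and over a dense open subset of $V$ the family of normalizations is Lagrangian.
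\end{lemma}

\begin{proof}
Let $S^\circ$ be $S$ in the first two cases, and the complement of the cycle in the third. It carries a nowhere vanishing logarithmic two-form $\sigma_S$. Let $\Gamma$ be a general curve of $V$, of arithmetic genus $p$. The Hilbert scheme is smooth of dimension $p$ at $\Gamma$. For regular surfaces this follows from $\OO_\Gamma(\Gamma)\cong\omega_\Gamma$. For abelian surfaces it is a $\PP^{p-2}$-bundle over a component of the Picard scheme. In the semiuniversal deformation of a plane curve singularity, the $\delta$-constant locus has pure codimension $\delta$ \cite{diazharris}. Hence $\dim V\geq p-(p-g)=g$.

Shrink $V$, let $f:\CC\to S^\circ$ be the natural map, and put $\sigma=f^*\sigma_S$. Suppose that the contraction map kills a nonzero local vector field. Then $\sigma$ vanishes on the surface lying over an integral curve. So $f$ has rank one on this surface, and the image curve does not move. This is impossible, since $V$ lies in the Hilbert scheme. Thus $c$ is generically injective. As $\dim V\geq g$, it is generically an isomorphism.
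\end{proof}

Next we identify the fixed part.

\begin{prop}\label{fixed}
Let $V$ be a Severi variety of genus $g\geq3$ on a K3 or abelian surface $S$, and assume that $\Hf\neq0$. Then, after a generically finite base change, $f:\CC\to S$ factors as $\CC\to A\dashrightarrow S$ for an abelian surface $A$, and $\Hf=H^1(A,\Q)$.
\end{prop}

\begin{proof}
Since $K_C$ has no base points, $\sigma=f^*\sigma_S$ vanishes nowhere, and $f$ is smooth. At a point $x$ of a fibre $C$, the space $\ker df$ projects isomorphically onto the hyperplane $c^{-1}H^0(K_C(-x))$ of the tangent space of $V$.

Let $S'$ be the normalization of $S$ in the algebraic closure of $\C(S)$ inside $\C(\CC)$. Then $f$ lifts to $f':\CC\to S'$. Local analytic sections of $f$ give local sections of the finite map $S'\to S$ through every point of $S''=f'(\CC)$. As $S'$ is normal, $S'\to S$ is \'etale at these points. So $f'$ is smooth, and $S''$ is a smooth open subset of $S'$. Let $\tilde S$ be a smooth projective compactification of $S''$.

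Let $\alpha\in W_0$, viewed as a flat section of $\pi_*\omega_{\CC/V}$. By the theorem of the fixed part, it is the restriction of a closed regular one-form $\Omega$ on $\CC$. By Proposition \ref{KS}, the vector field $c^{-1}(\alpha)$ has a unique lift $\theta$ to $\CC$. The one-form $\Omega'=\iota_\theta\sigma$ restricts to $\alpha$ on the fibres and vanishes on $\ker df$. Thus $\Omega'=\Omega+\pi^*\tau$ for a one-form $\tau$ on $V$, and $d\Omega'=\pi^*d\tau$ vanishes on the fibres of $f$. So $d\tau$ vanishes on all the hyperplanes $c^{-1}H^0(K_C(-x))$. It is then divisible by $g\geq3$ independent linear forms, hence $d\tau=0$.

So $\Omega'$ is closed and vanishes on $\ker df'$. Since $\C(S'')$ is algebraically closed in $\C(\CC)$, it is the pullback of a closed rational one-form on $S''$. This form is regular because $f':\CC\to S''$ is smooth and surjective. Therefore $\alpha$ lies in the image of $H^1(S'',\C)\to H^1(C,\C)$. As $C$ is projective, this image equals that of $H^1(\tilde S,\C)$ \cite[3.2.18]{hodge2}. It is real and monodromy invariant, so $\Hf$ is the image of $H^1(\tilde S,\Q)$. In particular $\tilde S$ is irregular.

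The pullback of $\sigma_S$ is a holomorphic two-form on $\tilde S$ without zeros on $S''$. The curve $\Gamma'=f'(C)$ is birational to $C$, and it satisfies $K_{\tilde S}\cdot\Gamma'=0$. By adjunction $\Gamma'^{\,2}>0$. By the Hodge index theorem, no multiple of $K_{\tilde S}$ has a moving part. Thus $\tilde S$ has Kodaira dimension $0$, with $p_g=1$ and $q>0$, so it is the blow-up of an abelian surface $A$. The image of $C$ generates $A$, so $H^1(A,\Q)$ injects into $H^1(C,\Q)$.
\end{proof}

\begin{teo}\label{K3}
Let $V$ be a Severi variety of genus $g$ satisfying \eqref{star} on a projective K3 or abelian surface $S$.
\begin{enumerate}
\item If $S$ is abelian, then $\Hf=H^1(S,\Q)$ and $\Mon^0=\Sp_{2g-4}$.
\item Let $S$ be a K3 surface. If there is a dominant rational map $A\dashrightarrow S$ from an abelian surface such that the general curve of $V$ is the birational image of a curve on $A$, then $\Mon^0=\Sp_{2g-4}$. Otherwise $\Mon^0=\Sp_{2g}$.
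\end{enumerate}
\end{teo}

\begin{proof}
By Lemma \ref{severi} and Theorem \ref{main}, $\Mon^0=\Sp(\Hv)$. By Proposition \ref{fixed}, either $\Hf=0$, or $\dim\Hf=4$ and the curves come from an abelian surface. Conversely, if they lie on or come from an abelian surface $A$, then after a generically finite base change $\CC$ maps to $A$. Hence $H^1(A,\Q)\subset\Hf$.
\end{proof}

\begin{cor}
Let $S$ be a projective K3 surface of Picard number at most $16$. Let $C$ be the normalization of a very general curve in a Severi variety of genus $g\geq9$ on $S$. Then the Hodge group of the Jacobian $JC$ is $\Sp_{2g}$. In particular $\End(JC)=\Z$, and $C$ has no map of degree at least $2$ to a curve of positive genus.
\end{cor}

\begin{proof}
A dominant map $A\dashrightarrow S$ embeds the transcendental lattice of $S$ into that of $A$, which has rank at most $5$. So there is no such map, and $\Mon^0=\Sp_{2g}$. At a very general point, $\Mon^0$ is contained in the Hodge group \cite[Theorem 1]{andre}.
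\end{proof}

\begin{remark}
The exceptional case does occur. Take any Severi variety of genus $g$ on an abelian surface $A$. Its general member avoids $A[2]$ and is not invariant under $-1$, since the family is stable under translations. The images of these curves in the Kummer surface of $A$ form a $g$-dimensional family of curves of genus $g$. By Lemma \ref{severi}, this family is dense in a Severi variety.
\end{remark}

\section{Application to toric and del Pezzo surfaces}\label{sec:toric}

Let $S$ be a smooth projective rational surface with an anticanonical cycle $D$, and let $\sigma_S$ be a two-form with divisor $-D$. We begin with the curves that do not meet $D$.

\begin{lemma}\label{nofixed}
Let $V$ be a Severi variety of genus $g\geq2$ on $S$ whose general curve is disjoint from $D$. Then $\Hf=0$.
\end{lemma}

\begin{proof}
Suppose that $\Hf\neq0$. By Lemma \ref{severi} and Proposition \ref{KS}, the moduli map of $V$ has fibres of positive dimension. So there are a smooth algebraic curve $B$ and a dominant morphism $C\times B\to S\smallsetminus D$. Let $\bar B$ be the smooth completion of $B$, and let $\sigma'$ be the pullback of $\sigma_S$ to $C\times\bar B$. It has at most simple poles, along a smooth divisor. Blowing up a point creates no new pole and keeps the polar divisor smooth. So $\sigma'$ has a pole along only finitely many divisorial valuations.

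On the other hand, $\sigma_S$ has a simple pole along infinitely many divisorial valuations, obtained by repeatedly blowing up nodes of the polar divisor. Each of them extends to a divisorial valuation of the finite extension $\C(C\times B)$ of $\C(S)$, along which $\sigma'$ has a simple pole. This is a contradiction.
\end{proof}

The general case follows by fixing the intersection of the curves with $D$.

\begin{teo}\label{toric}
Every Severi variety $V$ of genus $g$ on $S$ satisfying \eqref{star} has $\Mon^0=\Sp_{2g}$.
\end{teo}

\begin{proof}
Let $V^\circ\subset V$ be a smooth dense open subset that meets no other Severi variety of genus $g$, and over which the normalizations form a smooth family with constant Clifford index. Take a curve $\Gamma$ in $V^\circ$.

There are two kinds of blow-up which again produce an anticanonical cycle. We can blow up a node of $D$ and take the reduced total transform, or blow up a smooth point of $D$ and take the strict transform. After finitely many blow-ups of the first kind, $\Gamma$ avoids the nodes of $D$. Each blow-up of the second kind at a point of $\Gamma\cap D$ then lowers $\Gamma\cdot D$. So we reach a pair $(S',D')$ on which the strict transform $\Gamma'$ is disjoint from $D'$.

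Let $V'$ be a Severi variety of genus $g$ on $S'$ containing $\Gamma'$. Its general curve is disjoint from $D'$. Pushing the curves of $V'$ forward to $S$ gives an irreducible family of integral curves of genus $g$ containing $\Gamma$. So a dense open subset of $V'$ maps to $V^\circ$, and its family of normalizations is pulled back from $V^\circ$. In particular $V'$ satisfies \eqref{star}, and its connected monodromy group is contained in that of $V$. By Lemma \ref{severi}, Theorem \ref{main} and Lemma \ref{nofixed}, the group of $V'$ is $\Sp_{2g}$.
\end{proof}

\end{document}
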